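\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Ant}{\operatorname{Ant}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{prob}{Problem}[section]

\begin{document}

\title[CAT(1) manifolds of bounded volume]
{Differentiable regularity of CAT(1) manifolds of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which smooth structures can occur on a closed connected Riemannian
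manifold with sectional curvature at most $1$, injectivity radius at least
$\pi$, and volume at most $\Lambda$ times that of the unit sphere.
We prove that in high dimensions such a manifold is obtained from the standard
sphere by twisting along a family of diffeomorphisms of a sphere whose
dimension depends only on $\Lambda$. Conversely, all twists taken from a fixed
compact family have bounded volume. Hence there are exotic spheres of uniformly
bounded volume ratio in all dimensions $8i+1$ and $8i+2$ with $i\ge1$, while the
volume ratios of the Milnor spheres diverge. For $\Lambda=21/20$ only the
standard sphere occurs. We also obtain a dimension-free bi-Lipschitz regularity
theorem for $\CAT(0)$ spaces of small volume growth.
\end{abstract}

\maketitle

\section{Introduction}

A closed Riemannian manifold is $\CAT(1)$ exactly when its sectional curvature
is at most $1$ and its injectivity radius is at least $\pi$. We call it a
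\emph{$\CAT(1)$ manifold}. Any metric on a closed manifold becomes $\CAT(1)$
after rescaling, so what carries information is the \emph{volume ratio}
\[
V(M):=\Haus^m(M)/\Haus^m(\Sph^m)\ge1,\qquad m=\dim M .
\]
This number is also the Euclidean volume growth of the $\CAT(0)$ cone over $M$.

Coghlan--Itokawa \cite{CI} showed that a simply connected, even-dimensional,
positively curved $\CAT(1)$ manifold with $V(M)\le3/2$ is homeomorphic to a
sphere. Lytchak--Nagano \cite[Theorem 8.3]{LN2} obtained the same conclusion
from $V(M)<3/2$ alone, even for singular spaces. Nagano raised the bound to
$3/2+\delta_m$ for homology manifolds \cite{N2}, and derived conditions on the
volume growth under which a $\CAT(0)$ space is homeomorphic to $\R^n$ \cite{N3}.
For later developments see \cite{CaS,N4,N5}. In Problem 1.1 of \cite{N2} and of
\cite{N3} he asked for the optimal bounds, and in \cite{N2} he singled out the
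Riemannian case.

These sphere theorems do not identify the smooth structure. In that direction,
\cite[Theorem 1.10]{N1} and Shikata's theorem \cite{Sh} show that $M$ is
diffeomorphic to $\Sph^m$ if $V(M)<1+\delta_m$, for an unspecified
$\delta_m>0$ depending on $m$.

Here we describe what a volume bound independent of the dimension says about the
smooth structure. It does not force the structure to be standard, but it confines
all twisting to a bounded number of directions.

\subsection{Main results}

For $q\ge2$, $k\ge3$ and a smooth map $\beta\colon\Sph^q\to\Diff(\Sph^{k-1})$,
we define the \emph{twisted join}
\[
\Sigma(\beta):=(\Sph^q\times D^k)\cup(D^{q+1}\times\Sph^{k-1}),
\]
where the boundary point $(b,y)$ of the second piece is glued to
$(b,\beta(b)y)$. This is a smooth manifold homeomorphic to $\Sph^{q+k}$.

Our first result is the following structure theorem:

\begin{thm}\label{thm:structure}
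For every $\Lambda\in[1,\infty)$ there exists $k\ge3$ with the following
property: If a connected $\CAT(1)$ manifold $M$ of dimension $m\ge k+2$
satisfies $V(M)\le\Lambda$, then it is diffeomorphic to $\Sigma(\beta)$ for some
$\beta\colon\Sph^{m-k}\to\Diff(\Sph^{k-1})$.
\end{thm}

The point is that $k$ does not depend on $m$. In the terminology of \cite{CSS},
the \emph{disc of origin} of $M$ in the Gromoll filtration is bounded in terms of
the volume ratio alone.

We have the following converse:

\begin{thm}\label{thm:converse}
For every $k\ge3$ and every compact subset $K$ of $\Diff(\Sph^{k-1})$ there
exists $\Lambda\in[1,\infty)$ with the following property: For every $q\ge2$ and
every smooth $\beta\colon\Sph^q\to\Diff(\Sph^{k-1})$ with values in $K$, the
manifold $\Sigma(\beta)$ carries a $\CAT(1)$ Riemannian metric of volume ratio at
most $\Lambda$.
\end{thm}

The two theorems separate the two classical families of exotic spheres. The
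\emph{Milnor sphere} of dimension $4i-1$, $i\ge2$, is the boundary of the
$E_8$-plumbing. A \emph{Hitchin sphere} is a homotopy sphere with non-zero
$\alpha$-invariant. It is exotic, and it has no metric of positive scalar
curvature \cite{Hi}.

\begin{thm}\label{thm:exotic}
The following hold:
\begin{enumerate}
\item There exists $\Lambda_0<\infty$ such that, for every $m\ge9$ with
$m\equiv1,2\pmod 8$, some $m$-dimensional Hitchin sphere carries a $\CAT(1)$
Riemannian metric of volume ratio at most $\Lambda_0$.
\item The infimum of the volume ratios of $\CAT(1)$ Riemannian metrics on the
Milnor sphere of dimension $4i-1$ tends to infinity with $i$.
\end{enumerate}
\end{thm}

So no differentiable volume sphere theorem can have a pinching constant that tends
to infinity with the dimension. An absolute constant is the most one can ask for,
and we obtain one:

\begin{thm}\label{thm:sphere}
Every $m$-dimensional $\CAT(1)$ manifold $M$ with $V(M)\le21/20$ is
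diffeomorphic to $\Sph^m$.
\end{thm}

This comes from a statement on singular spaces. As in \cite{N3}, put
$\G_0^n(X):=\limsup_{t\to\infty}\Haus^n(U_t(p))/\omega_0^n(t)$, where $U_t(p)$ is
the open ball and $\omega_0^n(t)$ is the volume of a $t$-ball in $\R^n$.

\begin{thm}\label{thm:bilip}
There is a function $\lambda\colon(0,1/20]\to[1/50,1)$ with
$\lambda(\delta)=1-O(\delta\log(1/\delta))$ and the following property, for all
$n$: If a purely $n$-dimensional, proper, geodesically complete $\CAT(0)$ space
$X$ satisfies $\G_0^n(X)\le1+\delta$ with $\delta\le1/20$, then there is a
homeomorphism $F\colon X\to\R^n$ with
\[
\lambda(\delta)\,d(x,x')\le|F(x)-F(x')|\le(1+\delta)\,d(x,x')
\quad\text{for all }x,x'\in X.
\]
\end{thm}

This makes \cite[Theorem 1.1]{N3} explicit and independent of $n$. By comparing
volumes, one sees that a two-dimensional cone of angle $2\pi(1+\delta)$ requires
distortion at least $\sqrt{1+\delta}$. So the estimate is optimal up to the
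logarithm and a constant factor.

\subsection{Relations with earlier work}

Theorem \ref{thm:structure} rests on an almost splitting theorem
(Theorem \ref{thm:split}): if $V(M)\le\Lambda$, then the cone over $M$ has an
almost Riemannian submersion onto a Euclidean space whose dimension is smaller by
only a bounded amount. This map behaves like the strainer maps of \cite{LN1,N3}.
Those have single distance or Busemann functions as coordinates, and their errors
grow with the number of coordinates. We use averages of Busemann functions
instead, as in Besson--Courtois--Gallot \cite{BCG} and Burago--Ivanov \cite{BI}.
The use of the Liouville measure under an injectivity radius bound follows Berger
and Croke (see \cite{Cr}), and the passage from spectral gap to concentration is
that of Gromov--Milman \cite{GM}.

The idea that independent distance functions push a sphere down the Gromoll
filtration is due to Gromoll \cite{Gr} and Grove--Wilhelm \cite{GW}, who worked
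with lower curvature bounds. Weiss \cite{We} used this filtration to exclude
quarter-pinched metrics on the Milnor spheres. In Theorem \ref{thm:converse} we
use a parametrized form of the twisted neck of Farrell--Jones \cite{FJ}. The
diffeomorphisms behind Theorem \ref{thm:exotic} (1) come from
Crowley--Schick--Steimle \cite{CSS} and Adams \cite{Ad}.

\subsection{Outlines of the proofs of the main results}

At each point $x$ of a $\CAT(1)$ manifold $M$ the logarithm gives a $1$-Lipschitz
map $\Phi_x$ onto the unit sphere. We fix a point $o$ and average the functions
$\cos d(\cdot,y)$ against the coordinates of $\Phi_o(y)$. The differential of the
resulting map at $x$ is the covariance matrix of $\Phi_x$ and $\Phi_o$. We control
it in two regimes.
\begin{enumerate}
\item If $V(M)$ is close to $1$, then corresponding half-spaces of $\Phi_x$ and
$\Phi_o$ nearly coincide in measure, and the covariance matrix is invertible. This
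also works on Tits boundaries, and gives Theorems \ref{thm:sphere} and
\ref{thm:bilip}.
\item If $V(M)$ is only bounded, then $M$ has the concentration of measure of a
round sphere, up to a constant. Every large orthonormal family of coordinates of
$\Phi_o$ then contains one that is almost linear along typical geodesics. We show
that such a coordinate points to a point with a small antipodal set. This turns
information about typical $x$ into information about all $x$, and gives
Theorem \ref{thm:structure}.
\end{enumerate}
For Theorem \ref{thm:converse} we smooth the singular join of $\Sph^q$ and a large
round $(k-1)$-sphere, and hide the twist in a thin tube around $\Sph^q$. The
derivatives of $\beta$ affect the width of the tube but not the limiting volume.

\subsection{Organization}

Section 2 fixes notation. Section 3 treats Gaussian averages of Busemann
functions. Section 4 contains the almost splitting theorem. In Section 5 we
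recognize twisted joins and construct metrics on them. Section 6 completes the
proofs of Theorems \ref{thm:structure}--\ref{thm:bilip}.

\subsection{Problem}

We do not claim that $21/20$ is optimal. The following remains open:

\begin{prob}
\begin{enumerate}
\item Is every $\CAT(1)$ manifold with $V(M)<3/2$ diffeomorphic to the standard
sphere?
\item In Theorem \ref{thm:structure}, can $\beta$ be chosen with values in a
compact set depending only on $\Lambda$?
\end{enumerate}
\end{prob}

\section{Preliminaries}

Our references for metric geometry are \cite{BH,LN1}, and for Riemannian geometry
\cite{Ch}. We put $\varphi(t):=(2\pi)^{-1/2}e^{-t^2/2}$ and
$Q(t):=\int_t^\infty\varphi$.

\subsection{Euclidean cones}

Let $\Sigma$ be a $\CAT(1)$ space. We regard it as the unit sphere about the
vertex $0$ of the Euclidean cone $C_0(\Sigma)$, and write $|t\xi|:=t$ and
\[
\ip{s\xi}{t\eta}:=st\cos\min\{d(\xi,\eta),\pi\}.
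\]
For $p\in\Sigma$ the function $-\ip{p}{\cdot}$ is a Busemann function, so
$\ip{p}{\cdot}$ is concave and $1$-Lipschitz. We put
$\Ant(p):=\{q\in\Sigma\mid d(p,q)\ge\pi\}$. If $q\in\Ant(p)$, then
$\ip p\cdot+\ip q\cdot\le0$.

\subsection{Busemann functions}\label{sub:busemann}

Let $X$ be a proper, geodesically complete $\CAT(0)$ space with Tits boundary
$\Sigma$, and let $C:=C_0(\Sigma)$. For $y=t\xi\in C$ we put $\ell_y:=-tb_\xi$,
where $b_\xi$ is the Busemann function of $\xi$ vanishing at a fixed base point.
For $x\in X$ we define $\Phi_x\colon C\to T_xX$ by $\Phi_x(t\xi):=t\xi'_x$, where
$\xi_x'$ is the direction of the ray from $x$ to $\xi$. This map is surjective,
$1$-Lipschitz and norm-preserving. Hence
\begin{equation}\label{eq:mono}
\ip{\Phi_xy}{\Phi_xz}\ge\ip yz .
\end{equation}

\begin{lem}\label{lem:sandwich}
Let $c$ be a line in $X$ with $p=c(\infty)$ and $q=c(-\infty)$. For $s<s'$ put
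$f(y):=(\ell_y(c(s'))-\ell_y(c(s)))/(s'-s)$. Then $q\in\Ant(p)$, the function $f$
is $1$-Lipschitz on $C$, and $\ip p\cdot\le f\le-\ip q\cdot$.
\end{lem}

\begin{proof}
At $x=c(t)$ the directions $\Phi_xp$ and $\Phi_xq$ are antipodal. By the first
variation formula, the right derivative of $\ell_y\circ c$ at $t$ is
$\ip{\Phi_xp}{\Phi_xy}$. This is $1$-Lipschitz in $y$. By \eqref{eq:mono} it is at
least $\ip py$, and at most $-\ip{\Phi_xq}{\Phi_xy}\le-\ip qy$. Now integrate in
$t$.
\end{proof}

We may take for $X$ the cone $C$ itself, with base point $0$. Then
$\ell_y(x)=\ip xy$. For $x\in\Sigma$ we have $T_xC=\R\times T_x\Sigma$, the map
$\Phi_x$ differs from $\log_x\colon C\to T_xC$ by a translation along $\R$, and
$\ip{\Phi_xx}{\Phi_xy}=\ip xy$.

\subsection{CAT(0) spaces of finite volume growth}\label{sub:growth}

Suppose in addition that $X$ is purely $n$-dimensional, $n\ge2$, and that
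$\G_0^n(X)<\infty$. By \cite[Propositions 3.4, 3.5 and 3.7]{N3}, the space
$\Sigma$ is compact, geodesically complete and purely $(n-1)$-dimensional, and in
$C$ we have
\begin{equation}\label{eq:growth}
\frac{\Haus^n(U_r(0))}{\omega_0^n(r)}
=\frac{\Haus^{n-1}(\Sigma)}{\Haus^{n-1}(\Sph^{n-1})}=\G_0^n(X).
\end{equation}
If this number is less than $3/2$, then $\Sigma$ is homeomorphic to $\Sph^{n-1}$
by \cite[Theorem 8.3]{LN2}.

A point of $C$ is \emph{regular} if its tangent space is isometric to $\R^n$. By
\cite[Theorems 1.2, 1.3 and Section 11]{LN1}, regular points are dense and have
full $\Haus^n$-measure, and for every $\epsilon>0$ each of them has a neighborhood
that is $(1+\epsilon)$-bi-Lipschitz to an open subset of $\R^n$. We apply the
Euclidean coarea formula in these charts and Eilenberg's inequality on the
remaining null set (see \cite{Fe}). This gives
\begin{equation}\label{eq:coarea}
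\int_{\R}\int_{\{f=t\}}\rho\,d\Haus^{n-1}\,dt\le\int_C\rho\,d\Haus^n
\end{equation}
for every $1$-Lipschitz function $f$ and every Borel function $\rho\ge0$.

\subsection{CAT(1) manifolds}\label{sub:manifold}

Let $M$ be a connected $\CAT(1)$ manifold of dimension $m\ge2$. Put $n:=m+1$ and
$C:=C_0(M)$. Then $C-\{0\}$ is a Riemannian manifold. For $x\in M$ we have
$T_xC=\R x\oplus T_xM$, and
\[
\Phi_x(\exp_x rv)=(\cos r)\,x+(\sin r)\,v\qquad(|v|=1,\ 0\le r<\pi),
\]
while $\Phi_x=-x$ on $\Ant(x)$. The function $\ip\cdot y$ is $C^1$ on $C-\{0\}$,
and its gradient at $x\in M$ is $\Phi_xy$.

The set $\Ant(p)$ is connected, because it is the decreasing intersection of the
complements of the smooth open balls $U_r(p)$, $r<\pi$.

\subsection{The Gromoll filtration}\label{sub:gromoll}

Let $\Diff_\partial(D^l)$ be the group of diffeomorphisms of $D^l$ that are the
identity near the boundary. A class in $\pi_q\Diff_\partial(D^l)$ gives a
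diffeomorphism of $D^{q+l}$, and hence a twisted sphere of dimension $q+l+1$. The
least $l$ from which a homotopy sphere arises in this way is its \emph{disc of
origin} \cite{Gr,CSS}. Regard $\Diff_\partial(D^l)$ as a subgroup of
$\Diff(\Sph^l)$. If $\beta$ represents the class, then the twisted sphere is
$\Sigma(\beta)$ up to orientation, since the gluing map of $\Sigma(\beta)$ can be
taken to be supported in a disc $D^q\times D^l$.

Multiplication $O(k)\times\Diff_\partial(D^{k-1})\to\Diff(\Sph^{k-1})$ is a
homotopy equivalence, and families of linear maps extend over $D^k$. Hence every
twisted join with fiber $\Sph^{k-1}$ has disc of origin at most $k-1$.

\section{Gaussian averages of Busemann functions}

In this section $X$, $\Sigma$ and $C$ are as in Subsection \ref{sub:growth}, and
$\G_0^n(X)\le1+\delta$ with $0<\delta\le1/20$. In particular $C$ is homeomorphic
to $\R^n$. We put
\[
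\rho(y):=(2\pi)^{-n/2}e^{-|y|^2/2},\qquad\gamma:=\rho\,\Haus^n .
\]
By \eqref{eq:growth} we have $\gamma(C)\le1+\delta$. Let $\gamma_n$ be the
standard Gaussian measure on $\R^n$.

For a regular $p\in\Sigma$ the map $\Phi_p\colon C\to T_pC=\R^n$ is surjective,
$1$-Lipschitz and norm-preserving, so $(\Phi_p)_*\gamma\ge\gamma_n$. Thus
$\gamma\{\ip p\cdot\ge t\}\ge Q(t)$ for all $t$. The left side is upper
semicontinuous in $p$, so this holds for all $p\in\Sigma$. Since $Q$ is
continuous, we get
\begin{equation}\label{eq:half}
\gamma\{\ip p\cdot>t\}\ge Q(t)\qquad(p\in\Sigma,\ t\in\R).
\end{equation}
Fix a regular $o\in\Sigma$, and put $\Psi:=\Phi_o\colon C\to\R^n$. Let
$\theta\le1$ be the density of $\gamma_n$ with respect to $\Psi_*\gamma$, and put
$\gamma_o:=(\theta\circ\Psi)\gamma$. Then $\gamma_o\le\gamma$ and
$\Psi_*\gamma_o=\gamma_n$.

\subsection{Fibers of the logarithm}

The following is in the spirit of \cite[Section 2]{Th}.

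\begin{lem}\label{lem:fiber}
The fibers of $\Psi$ are connected.
\end{lem}

\begin{proof}
We may replace $\Psi$ by $\log_o$. Let $S$ be the preimage of a closed ray
$[0,\infty)v$, $|v|=1$. It is closed, and star-shaped about $o$.

We claim that every compact subset of $C-S$ contracts in $C-S$. Slide it along the
geodesics from $o$ into a small metric sphere $S_r(o)$. Its directions remain in a
fixed compact set not containing $v$. Then contract it along geodesics to a point
of $S_r(o)$ with direction $-v$. As $r\to0$, the map $\log_o$ changes distances in
the $r$-ball by $o(r)$ (see \cite[Section 5]{LN1}). So the images of these
geodesics are $o(r)$-close to Euclidean segments whose distance from the ray is
comparable to $r$. This proves the claim.

Alexander duality now gives $\check H_c^1(S)\cong\tilde H_{n-2}(C-S)=0$, so $S$
has one end. Suppose that a fiber $S\cap S_r(o)$ is the disjoint union of two
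non-empty compact sets. Extending the geodesics from $o$ through these sets, we
split $S-U_r(o)$ into two disjoint closed unbounded sets. This is a contradiction.
\end{proof}

\subsection{Flux through level sets}

Let $f\colon C\to\R$ be $1$-Lipschitz. For a unit vector $w\in\R^n$ put
$\psi:=\ip w\Psi$ and $b(t):=\int_{\{f>t\}}\psi\,d\gamma_o$. Since $\psi$ has mean
zero under $\gamma_o$, we have
\begin{equation}\label{eq:layer}
\int f\psi\,d\gamma_o=\int_{\R}b(t)\,dt .
\end{equation}

\begin{lem}\label{lem:flux}
For every Borel set $I\subset\R$ we have $\int_I|b|\le\gamma(f^{-1}(I))$.
\end{lem}

\begin{proof}
The closed sets $B:=\Psi\{f\ge t\}$ and $B':=\Psi\{f\le t\}$ cover $\R^n$. By
Lemma \ref{lem:fiber} their intersection is $Z:=\Psi\{f=t\}$. Thus
$\partial B\subset Z$, and $\{f>t\}$ agrees with $\Psi^{-1}(B)$ outside
$\Psi^{-1}(Z)$. By \eqref{eq:coarea}, for almost every $t$ the set $Z$ has locally
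finite $\Haus^{n-1}$-measure. For such $t$ the set $\Psi^{-1}(Z)$ is
$\gamma_o$-null and $B$ has locally finite perimeter. The Gauss--Green formula
gives
\[
|b(t)|=\Bigl|\int_B\ip wz\,d\gamma_n(z)\Bigr|
\le\int_Z\rho\,d\Haus^{n-1}\le\int_{\{f=t\}}\rho\,d\Haus^{n-1}.
\]
Integrate over $I$ and apply \eqref{eq:coarea}.
\end{proof}

\subsection{The covariance estimate}

Define $T>0$ by $Q(T)=\delta$, and put
\[
\lambda(\delta):=1-6\delta-4T\varphi(T).
\]
For $\delta\le1/20$ we have $T>1.644$ and $T\varphi(T)<0.17$, so
$\lambda(\delta)>1/50$. As $\delta\to0$ we have
$T\varphi(T)\sim2\delta\log(1/\delta)$.

\begin{prop}\label{prop:cov}
Let $p\in\Sigma$ and $q\in\Ant(p)$. If $f\colon C\to\R$ is $1$-Lipschitz and
$\ip p\cdot\le f\le-\ip q\cdot$, then the vector $\bar f:=\int f\,\Psi\,d\gamma_o$
satisfies
\[
|\bar f|\le1+\delta,\qquad\ip{\bar f}{\Psi p}\ge\lambda(\delta).
\]
\end{prop}

\begin{proof}
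The first inequality follows from \eqref{eq:layer} and Lemma \ref{lem:flux}.

For the second, take $w=\Psi p$. Then $\psi\ge\ip p\cdot$ by \eqref{eq:mono}. So
both $\{f>t\}$ and $\{\psi>t\}$ contain $H_t:=\{\ip p\cdot>t\}$, and
$\gamma(H_t)\ge Q(t)$. The complement of $\{f>t\}$ contains
$\{\ip q\cdot\ge-t\}$, and the complement of $\{\psi>t\}$ has
$\gamma_o$-measure $1-Q(t)$. So both complements have $\gamma$-measure at least
$1-Q(t)$. Since $\gamma(C)\le1+\delta$, each of $\{f>t\}$ and $\{\psi>t\}$ exceeds
$H_t$ by a set of measure at most $\delta$.

Under $\gamma_o$ the function $\psi$ is standard Gaussian. Its integral over
$\{\psi>t\}$ is $\varphi(t)$, and its integral over a set of measure at most
$\delta$ has absolute value at most $\varphi(T)$. Hence
$b(t)\ge\varphi(t)-2\varphi(T)$, and
\[
\int_{-T}^Tb\ge1-2\delta-4T\varphi(T).
\]
Moreover $\gamma\{f>T\}\le2\delta$, and
$\gamma\{f<-T\}\le\gamma(C)-\gamma(H_{-T})\le2\delta$. By Lemma \ref{lem:flux},
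the levels $|t|>T$ contribute at least $-4\delta$ to \eqref{eq:layer}.
\end{proof}

\section{Almost splitting}

In this section $M$ is as in Subsection \ref{sub:manifold}, and $V(M)\le\Lambda$.
The letter $A$ denotes positive constants depending only on $\Lambda$. Let $\mu$ be
the normalized volume of $M$, and let $\|\cdot\|$ be the $L^2$-norm for the
probability measure at hand. For $x,p\in M$ and $v\in T_xC$ we define functions on
$M$ by
\[
f_{x,v}:=\sqrt n\,\ip v{\Phi_x(\cdot)},\qquad
h_p:=f_{p,p}=\sqrt n\,\ip p\cdot .
\]
The function $f_{x,v}$ is $\sqrt n\,|v|$-Lipschitz. By \eqref{eq:mono},
\begin{equation}\label{eq:support}
h_p\le f_{x,\Phi_xp}\qquad\text{for all }x,p\in M.
\end{equation}

Let $c$ be a random unit speed geodesic whose initial vector has the normalized
Liouville distribution. Its law is invariant under time shifts and time reversal.
For a Lipschitz function $f$ we abbreviate $f(c(t))$ to $f(t)$. Then
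$\|f'(0)\|^2=m^{-1}\int|\nabla f|^2d\mu$.

Let $r\in(0,\pi)$ be independent of $c$, with density proportional to
$\sin^{m-1}r$. Thus $\|r-\pi/2\|\le A/\sqrt n$. We denote by $\mu_x$ the law of
$c(r)$ given $c(0)=x$. It is the pullback of the normalized round measure under
$\Phi_x$. Therefore
\[
\mu_x\le\Lambda\mu,\qquad\int\mu_x\,d\mu(x)=\mu,\qquad
\int f_{x,v}^2\,d\mu_x=|v|^2 .
\]
By the Bishop--G\"unther comparison, the ratio between the volume of a ball of
radius at most $\pi$ and that of the corresponding ball in $\Sph^m$ is
non-decreasing in the radius. So it lies between $1$ and $V(M)$. For fixed $t>0$
and $m\to\infty$ this gives, uniformly in $M$ and $p$,
\begin{equation}\label{eq:caps}
Q(t)/\Lambda-o(1)\le\mu\{h_p\ge t\}\le Q(t)+o(1).
\end{equation}

\subsection{Concentration of measure}

\begin{lem}\label{lem:poincare}
Every Lipschitz function $f$ on $M$ satisfies
\[
\operatorname{Var}_\mu f\le\frac An\int|\nabla f|^2\,d\mu .
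\]
If $f$ is $L\sqrt n$-Lipschitz, then for every $x$ its norms in $L^2(\mu)$ and in
$L^2(\mu_x)$ differ by at most $AL$. In particular $\|f_{x,v}\|\le A|v|$ in
$L^2(\mu)$.
\end{lem}

\begin{proof}
Let $\Omega\subset M$ be a domain with smooth boundary. The function
$x\mapsto\mu_x(\Omega)$ is continuous and has mean $\mu(\Omega)$. As $M$ is
connected, $\mu_x(\Omega)=\mu(\Omega)$ for some $x$. Then
$\Phi_x(\Omega\cap U_\pi(x))$ has normalized round measure $\mu(\Omega)$, and its
boundary lies in $\Phi_x(\partial\Omega)\cup\{-x\}$. Since $\Phi_x$ is
$1$-Lipschitz, the spherical isoperimetric inequality gives
\[
\Haus^{m-1}(\partial\Omega)\ge
2\min\{\mu(\Omega),1-\mu(\Omega)\}\,\Haus^{m-1}(\Sph^{m-1}).
\]
So the Cheeger constant of $M$ is at least
$2\Haus^{m-1}(\Sph^{m-1})/\Haus^m(M)\ge\sqrt n/A$. Cheeger's inequality gives the
first assertion. Since $\mu_x\le\Lambda\mu$, both norms of $f$ are then within
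$AL$ of $|\int f\,d\mu|$.
\end{proof}

Lemma \ref{lem:poincare} loses a constant. For the functions $f_{x,v}$, convexity
recovers the exact Gaussian exponent:

\begin{lem}\label{lem:tail}
If $|v|=1$, $0<\tau<\pi/2$ and $s\sin\tau\ge A$, then
\[
\mu\{f_{x,v}\ge s\}\le4\exp\Bigl(-\frac mn\,\frac{(s\sin\tau-A)^2}{2\tau^2}\Bigr).
\]
\end{lem}

\begin{proof}
Choose $q\in M$ with $\Phi_xq=-v$, and put $u:=-h_q$. By \eqref{eq:support} we
have $f_{x,v}\le u$. Applied at the point $c(0)$, the same inequality reads
\[
u(t)\ge u(0)\cos t+u'(0)\sin t\qquad(0\le t\le\pi).
\]
Condition on $c(0)$. By Lemma \ref{lem:poincare}, and since
$|u(r)-u(\pi/2)|\le\sqrt n\,|r-\pi/2|$, the variable $u(\pi/2)$ has bounded
$L^2$-norm. So for a suitable $A$ we have $u(\pi/2)\le A$ with conditional
probability at least $3/4$. Also $u'(0)\ge0$ with conditional probability at least
$1/2$. Hence with probability at least $\mu\{u\ge s\}/4$ we have
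\[
Y:=\frac{u(\pi/2-\tau)-u(\pi/2)}\tau\ge\frac{s\sin\tau-A}\tau .
\]
The variable $Y$ is a time average of $-u'$. By Jensen's inequality and
stationarity, $\E e^{tY}\le\E e^{-tu'(0)}\le e^{t^2n/2m}$ for all $t>0$. The last
step is the standard bound for a linear function on the unit sphere of $\R^m$.
Markov's inequality finishes the proof.
\end{proof}

\subsection{Almost linear coordinates}

Fix $o\in M$. For a unit vector $w\in T_oC$ put $\psi_w:=f_{o,w}$. Where $\psi_w$
is differentiable, put $a_w(x):=\nabla\psi_w(x)/\sqrt n\in T_xM$. Thus
$|a_w|\le1$.

We now consider a sequence of pairs $(M,o)$ with $V(M)\le\Lambda$ and
$m\to\infty$, and suppress the index. A sequence of unit vectors $w\in T_oC$ is
\emph{almost linear} if $\psi=\psi_w$ and $a=a_w$ satisfy
\begin{gather}
\|\psi(\pi/2)-\psi'(0)\|\to0,\label{eq:L1}\\
\iint|\psi(y)-f_{x,a(x)}(y)|^2\,d\mu(y)\,d\mu(x)\to0.\label{eq:L2}
\end{gather}

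\begin{lem}\label{lem:linear}
For each term of the sequence let $w_1,\dots,w_k$ be orthonormal in $T_oC$, with
$k\to\infty$. Then one can choose one of them for each term so as to obtain an
almost linear sequence.
\end{lem}

\begin{proof}
Put $Z:=k^{-1/2}(\psi_{w_1},\dots,\psi_{w_k})$. This map is
$\sqrt{n/k}$-Lipschitz and has norm $1$ in $L^2(\mu_o)$. Lemma
\ref{lem:poincare}, applied to $|Z|$, gives $\|Z(0)\|\to1$. Also
$\|Z'(0)\|^2\le n/m$. By stationarity, $t\mapsto Z(t)$ is a curve in $L^2$ of
speed at most $1+o(1)$ on a sphere of radius $1+o(1)$. Hence
$\kappa(t):=\E\ip{Z(0)}{Z(t)}$ satisfies
\[
\kappa(t)\ge\cos t-o(1)\quad\text{on }[0,3\pi/4],
\]
and $\|Z(r)-Z(\pi/2)\|\to0$.

Each $\psi_w$ has norm at most $A$ in $L^2(\mu_x)$, so
$|\int Z\,d\mu_x|\le Ak^{-1/2}$ for all $x$. Thus $\E\ip{Z(0)}{Z(r)}\to0$, and
$\kappa(\pi/2)\to0$. Differentiating
$\kappa(t+s)=\E\ip{Z(-s)}{Z(t)}$ at $s=0$ gives
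$\kappa'(t)=-\E\ip{Z'(0)}{Z(t)}$. So $\kappa'$ is uniformly Lipschitz. The
function $\kappa-\cos$ is asymptotically minimal at $\pi/2$, and hence
$\kappa'(\pi/2)\to-1$. It follows that
\[
\|Z(\pi/2)-Z'(0)\|^2\le2+2\kappa'(\pi/2)+o(1)\to0 .
\]

Next let $R_x(y)\in\R^k$ have the entries
$k^{-1/2}(\psi_{w_i}(y)-f_{x,a_{w_i}(x)}(y))$. The matrix with rows $a_{w_i}(x)$
has operator norm at most $1$, so $R_x$ is $2\sqrt{n/k}$-Lipschitz. We have
\[
R_{c(0)}(c(r))=Z(r)-(\sin r)Z'(0)\to0\quad\text{in }L^2 .
\]
This says that $\iint|R_x|^2d\mu_x\,d\mu(x)\to0$. By Lemma \ref{lem:poincare},
applied to $|R_x|$, we may replace $\mu_x$ by $\mu$. So the square of the left
side of \eqref{eq:L1} and the left side of \eqref{eq:L2} tend to zero on average
over $w_1,\dots,w_k$. Choose a vector that minimizes their sum.
\end{proof}

\subsection{Small antipodal sets}

\begin{prop}\label{prop:antipode}
Let $w$ be an almost linear sequence, and let $p\in M$ satisfy $\Phi_op=w$. Then
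$\psi=\psi_w$ satisfies $\|\psi\|\to1$ and $\|\psi-h_p\|\to0$, and
$\diam\Ant(p)\to0$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:grad}
|a(x)-\Phi_xp|\to0\quad\text{in $\mu$-measure}.
\end{equation}
Fix $T>1$. On $\{h_p\ge T\}$ we have $\psi\ge T$ and $f_{x,\Phi_xp}\ge T$, by
\eqref{eq:support}. Put $v(x):=a(x)+\Phi_xp$. By \eqref{eq:caps} and
\eqref{eq:L2}, for all $x$ outside a set of measure $o(1)$ we have
\begin{equation}\label{eq:large}
\mu\{f_{x,v(x)}\ge2T-1\}\ge Q(T)/(2\Lambda).
\end{equation}
Given $\eta\in(0,1)$, choose $\tau$ with $(\sin\tau)/\tau>1-\eta/2$. If
$|v(x)|\le2-\eta$, then Lemma \ref{lem:tail} with $s=(2T-1)/(2-\eta)$ bounds the
left side of \eqref{eq:large} by $e^{-\theta T^2/2}$ for some $\theta>1$
independent of $T$, once $T$ and $m$ are large. For large fixed $T$ this
contradicts \eqref{eq:large}. Thus $|v|\to2$ in measure. Both summands of $v$ have
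norm at most $1$, so \eqref{eq:grad} follows.

In particular $|a|\to1$ in measure. Since $\psi'(0)=\sqrt n\,\ip{a(c(0))}{c'(0)}$,
we see from \eqref{eq:L1} that $\|\psi\|\to1$, and that the law of $\psi$ tends to
the standard Gaussian law. The gradient of $h_p$ at $x$ is the part of
$\sqrt n\,\Phi_xp$ tangent to $M$. By \eqref{eq:grad} and Lemma
\ref{lem:poincare}, the variance of $\psi-h_p$ tends to zero. Its mean is
non-negative and bounded. If the mean tends to $\sigma$ along a subsequence, then
\eqref{eq:caps} gives $Q(t+\sigma)\ge Q(t)/\Lambda$ for all $t>0$. This forces
$\sigma=0$. Hence $\|\psi-h_p\|\to0$, and $\mu\{h_p\le-t\}\to Q(t)$ for every $t$.

Fix $\epsilon\in(0,1)$ and an integer $N>\Lambda$. Suppose that, along a
subsequence, $\Ant(p)$ contains points $q_1,\dots,q_N$ at mutual distances at least
$\epsilon$. For $t>0$ the sets $\{h_{q_i}\ge t\}$ lie in $\{h_p\le-t\}$. If two of
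them meet, then $q_i$ and $q_j$ are at distance less than $\pi$ and have a
midpoint $z$. Concavity on the cone gives
$h_{q_i}+h_{q_j}\le2\cos(d(q_i,q_j)/2)\,h_z$. So their intersection lies in
$\{h_z\ge t/\cos(\epsilon/2)\}$. Inclusion--exclusion and \eqref{eq:caps} yield in
the limit
\[
Q(t)\ge\frac N\Lambda\,Q(t)-N^2\,Q\Bigl(\frac t{\cos(\epsilon/2)}\Bigr),
\]
which is false for large $t$. Since $\Ant(p)$ is connected, its diameter is
therefore eventually at most $N\epsilon$.
\end{proof}

For $w\in T_oC$ we define a function on $C$ by
\[
F_w(x):=n\int_M\ip xy\,\ip w{\Phi_oy}\,d\mu(y).
\]
It is linear in $w$, positively homogeneous in $x$, and $C^1$ on $C-\{0\}$. For
$|w|=1$, $x\in M$ and $v\in T_xC$ we have
$\ip{\nabla F_w(x)}v=\int\psi_wf_{x,v}\,d\mu$.

\begin{prop}\label{prop:uniform}
In the situation of Proposition \ref{prop:antipode},
\[
\sup_{x\in M}|\nabla F_w(x)-\Phi_xp|\to0 .
\]
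\end{prop}

\begin{proof}
Choose $q_0$ with $\Phi_oq_0=-w$. The sequence $-w$ is also almost linear, so
$\|\psi+h_{q_0}\|\to0$. For $x\in M$ choose $q$ with $\Phi_xq=-\Phi_xp$. Both
$q_0$ and $q$ lie in $\Ant(p)$, and \eqref{eq:support} gives
\[
h_p\le f_{x,\Phi_xp}\le-h_q .
\]
The derivative of $z\mapsto h_z$ in a direction $v\in T_zM$ is $f_{z,v}$. By Lemma
\ref{lem:poincare} we get $\|h_q-h_{q_0}\|\le A\diam\Ant(p)\to0$. Therefore
$\|f_{x,\Phi_xp}-\psi\|\to0$, and hence $\ip{\nabla F_w(x)}{\Phi_xp}\to1$, both
uniformly in $x$.

It remains to show that $|\nabla F_w(x)|\le1+o(1)$. Let $f=f_{x,v}$ with $|v|=1$,
so that $\|f\|\le A$. Time reversal in \eqref{eq:L1} gives
$\|\psi(0)+\psi'(\pi/2)\|\to0$. By stationarity, $\E[\psi(t+\pi/2)f(t)]$ does not
depend on $t$. Hence
\begin{align*}
\int\psi f\,d\mu&=-\E[\psi'(\pi/2)f(0)]+o(1)=\E[\psi(\pi/2)f'(0)]+o(1)\\
&\le\|\psi\|\sqrt{n/m}+o(1)=1+o(1),
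\end{align*}
uniformly in $x$ and $v$.
\end{proof}

\subsection{The almost splitting theorem}

\begin{thm}\label{thm:split}
For every $\Lambda\in[1,\infty)$ and $\epsilon\in(0,1)$ there exists $k\ge3$ with
the following property: If $M$ is a connected $\CAT(1)$ manifold of dimension
$m\ge k$ with $V(M)\le\Lambda$, then there is a positively homogeneous map
$F\colon C_0(M)\to\R^{m+1-k}$, smooth away from $0$, such that for all $y\ne0$:
\begin{enumerate}
\item $(1-\epsilon)|w|\le|(dF_y)^*w|\le(1+\epsilon)|w|$ for all $w$;
\item if $v$ is the terminal direction of the geodesic from a point $x\ne y$ to
$y$, then
\[
\Bigl|dF_y(v)-\frac{F(y)-F(x)}{d(x,y)}\Bigr|\le\epsilon .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $\eta:=\epsilon/5$. Call a unit vector $w\in T_oC$ \emph{good} if there is
$p\in M$ such that $\diam\Ant(p)\le\eta$ and $F_w-\ip\cdot p$ is $\eta$-Lipschitz
on $C$. By Lemma \ref{lem:linear} and Propositions \ref{prop:antipode} and
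\ref{prop:uniform}, there is $k=k(\Lambda,\epsilon)\ge3$ that bounds the size of
every orthonormal family of vectors that are not good. Take a maximal such family.
All unit vectors orthogonal to it are good. So there is a subspace $W$ of
codimension $k$ in which all unit vectors are good.

Define $F\colon C\to W$ by $\ip Fw=F_w$. Approximate $F|_M$ in the $C^1$-topology
by a smooth map and extend homogeneously. We may thus assume that $F$ is smooth
away from $0$, and that for each unit $w\in W$ the function $\ip Fw-\ip\cdot p$ is
$2\eta$-Lipschitz for some $p$ with $\diam\Ant(p)\le\eta$. The gradient of
$\ip\cdot p$ has norm $1$, so (1) holds.

For (2), extend the geodesic to a line with ideal endpoints $p_\pm\in M$. Put
$d_\pm:=\min\{d(p,p_\pm),\pi\}$. Each $p_\pm$ is within $\pi-d_\pm$ of $\Ant(p)$,
and $d(p_+,p_-)\ge\pi$. Hence $d_++d_-\le\pi+\eta$. By Lemma \ref{lem:sandwich},
all difference quotients of $\ip\cdot p$ along the line lie in
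$[\cos d_+,-\cos d_-]$, an interval of length at most $\eta$. So the
$w$-component of the vector in (2) is at most $5\eta$.
\end{proof}

\section{Twisted joins}

\subsection{Recognition}

The first step below is a smooth version of the contractibility of fibers of
strainer maps \cite[Section 9]{LN1}.

\begin{prop}\label{prop:recognition}
Let $M$ be a connected $\CAT(1)$ manifold of dimension $m\ge k+2$, where $k\ge3$.
Suppose that $C_0(M)$ has a map $F$ as in Theorem \ref{thm:split} with
$\epsilon=1/20$. Then $M$ is diffeomorphic to $\Sigma(\beta)$ for some
$\beta\colon\Sph^{m-k}\to\Diff(\Sph^{k-1})$.
\end{prop}

\begin{proof}
Put $q:=m-k$, so that $F$ takes values in $\R^{q+1}$. By (1), $F$ is a submersion
away from $0$, and the component of a vector $v$ normal to the fiber has norm at
most $2|dF(v)|$.

Let $x\ne y$ lie in the same fiber $E_w:=F^{-1}(w)$, $w\in\Sph^q$. The distance
function $d_x$ is $C^1$ near $y$, and by (2) its gradient has normal component at
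most $1/10$. So $d_x$ is a proper function on $E_w$ with no critical points other
than $x$. Hence $E_w$ is diffeomorphic to $\R^k$ if it is non-empty.

For $\rho\ge20$ put $E^\rho:=\{y\mid|F(y)|=1,\ |y|\le\rho\}$. If $|F(y)|=1$ and
$|y|\ge20$, then the radial unit vector $\partial$ satisfies
$|dF(\partial)|=1/|y|$, so its normal component is at most $1/10$. Thus
$F\colon E^\rho\to\Sph^q$ is a proper submersion, also on the boundary. For large
$\rho$ it is a fiber bundle whose fibers are deformation retracts of the $E_w$.
These are contractible, so the bundle has a smooth section $s$.

Enlarge $\rho$ so that $\rho\ge20\max|s|$. Along $\partial E^\rho$, the gradient of
$d_{s(w)}$ makes an angle at most $\arcsin(1/20)$ with $\partial$. So the fiberwise
gradient of $d_{s(w)}$ points out of $E^\rho$. It has no zeros off the section.
The flow of a smooth approximation of this field identifies $E^\rho$ fiberwise
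with a small tubular neighborhood of the section. Thus $E^\rho$ is the disc bundle
of a vector bundle $\xi$ of rank $k$ over $\Sph^q$.

Radial projection identifies $E^\rho$ with $M\cap\{|F|\ge1/\rho\}$. On
$M\cap\{|F|\le1/\rho\}$ we have $|dF(\partial)|\le1/20$, so $F|_M$ is a submersion
there. Hence this set is a product $D^{q+1}\times N$ with $N$ closed. Comparing
boundaries, we find that the sphere bundle of $\xi$ is isomorphic to
$\Sph^q\times N$ as a smooth bundle. So $N$ is diffeomorphic to $\Sph^{k-1}$.
Since $O(k)\to\Diff(\Sph^{k-1})$ is injective on homotopy groups, $\xi$ is
trivial. Therefore $M$ is the union of $\Sph^q\times D^k$ and
$D^{q+1}\times\Sph^{k-1}$, glued by a diffeomorphism over $\Sph^q$.
\end{proof}

\subsection{Metrics on twisted joins}\label{sub:metrics}

Let $K$ and $\beta$ be as in Theorem \ref{thm:converse}. Let $g_B$ and $g_0$ be
the round metrics of $\Sph^q$ and $\Sph^{k-1}$. The complement of the two core
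spheres in $\Sigma(\beta)$ is $(0,\pi/2)\times\Sph^q\times\Sph^{k-1}$, with
coordinates $(r,b,y)$. Near $r=0$ the pair $(r,\beta(b)y)$ gives polar coordinates
on $D^k$. Near $r=\pi/2$ the pair $(\pi/2-r,b)$ gives polar coordinates on
$D^{q+1}$.

Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$
on $[2,\infty)$. Put $\hat\beta(b,y):=\beta(b)y$, and define positive semidefinite
tensors on $\Sph^q\times\Sph^{k-1}$ by
\[
G_\rho:=(1-\chi(\rho))\,\hat\beta^*g_0+\chi(\rho)\,g_0 .
\]
For $\kappa>0$ let $s$ be a smooth convex function that equals
$\kappa^{-1}\sinh\kappa\rho$ on $[0,3]$ and is affine, with slope $R>1$, on
$[4,\infty)$. Then
\[
a:=d\rho^2+s(\rho)^2G_\rho
\]
is a smooth tensor on $\Sph^q\times\R^k$, where $(\rho,\beta(b)y)$ are polar
coordinates on $\R^k$. It restricts to a complete metric $a_b$ on each fiber.

For large $\kappa$, each $a_b$ has negative curvature on $\{\rho\le3\}$ and
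non-positive curvature everywhere (compare \cite{FJ}). This is clear outside
$\{1\le\rho\le2\}$. On that set, $\kappa^2a_b$ has the form
$dt^2+(\sinh t)^2G_{t/\kappa}$ with $\kappa\le t\le2\kappa$. As $\kappa\to\infty$
it becomes locally $C^2$-close to the hyperbolic metric $dt^2+e^{2t}dz^2$,
uniformly for $\beta(b)\in K$. We fix such a $\kappa$. Then
\emph{$\kappa$ and $R$ depend only on $K$}.

Let $L\ge1$ be large and then $\epsilon>0$ small, both depending on $\beta$. Put
$\theta(r):=\chi(r/\epsilon-2)$, and solve
\begin{align*}
h_1''&=(1-\theta)\bigl(\sqrt{1+Lr^2}\bigr)''-\theta h_1,& h_1(0)&=1,& h_1'(0)&=0,\\
h_2''&=\epsilon^{-1}s''(r/\epsilon)-\theta h_2,& h_2(0)&=0,& h_2'(0)&=1 .
\end{align*}
For $r\ge4\epsilon$ both functions solve $h''+h=0$. At $r=4\epsilon$ we have
\begin{equation}\label{eq:data}
h_1=1+O(\epsilon^2),\quad h_1'=O(\epsilon),\quad
h_2=O(\epsilon),\quad h_2'=R+O(\epsilon^2).
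\end{equation}
So $(h_1,h_2)$ tends smoothly to $(\cos r,R\sin r)$ on $[\pi/6,\pi/4]$ as
$\epsilon\to0$. Using a fixed cutoff on this interval, we change $(h_1,h_2)$ to
$(\cos r,R\sin r)$ on $[\pi/4,\pi/2]$. Then
\[
g_\epsilon:=dr^2+h_1(r)^2g_B+h_2(r)^2G_{r/\epsilon}
\]
is a smooth Riemannian metric on $\Sigma(\beta)$. Its volume tends to that of the
spherical join $J:=\Sph^q*(R\,\Sph^{k-1})$, which is
$R^{k-1}\Haus^{q+k}(\Sph^{q+k})$. The space $J$ is $\CAT(1)$ since $R>1$.

\subsection{Curvature}

\begin{lem}\label{lem:curv}
If $L$ is large enough, then the sectional curvature of $g_\epsilon$ is at most
$1+o(1)$ as $\epsilon\to0$.
\end{lem}

\begin{proof}
For $r\ge3\epsilon$ the metric is a doubly warped product of round spheres. Its
curvature is at most $1$ wherever
\[
h_i''+h_i\ge0,\qquad h_i^2+h_i'^2\ge1\quad(i=1,2),\qquad h_1h_2+h_1'h_2'\ge0 .
\]
On $[3\epsilon,4\epsilon]$ these conditions hold because $h_1\ge1$, $h_1'>0$ and
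$h_2'\ge1$. They persist on $[4\epsilon,\pi/6]$, where the left sides are
constant. On $[\pi/6,\pi/2]$ the metric tends smoothly to that of $J$.

For $r\le3\epsilon$ put $\rho=r/\epsilon$. On the fixed compact manifold
$\{\rho\le3\}$ we have
\[
g_\epsilon=g_B+\epsilon^2\tilde a,\qquad\tilde a:=a+L\rho^2g_B .
\]
At a given point take normal coordinates on the base, with indices $i,j$, and
coordinates on the fiber, with indices $\mu,\nu$. The Christoffel symbols of the
first kind of $g_\epsilon$ at the point are $\epsilon^2\Gamma_{\cdot\cdot,\cdot}$,
where $\Gamma$ is computed from $\tilde a$. The inverse metric has
$g_\epsilon^{\mu\nu}=\epsilon^{-2}a^{\mu\nu}+O(1)$, where $(a^{\mu\nu})$ is the
inverse of $a_b$, and its other entries are $O(1)$. So the curvature tensor of
$g_\epsilon$ is $\mathrm{Rm}_B+\epsilon^2S+O(\epsilon^4)$, where
\begin{align*}
S_{pstu}={}&\tfrac12\bigl(\partial_s\partial_t\tilde a_{pu}
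+\partial_p\partial_u\tilde a_{st}
-\partial_p\partial_t\tilde a_{su}-\partial_s\partial_u\tilde a_{pt}\bigr)\\
&+a^{\mu\nu}\bigl(\Gamma_{st,\mu}\Gamma_{pu,\nu}-\Gamma_{su,\mu}\Gamma_{pt,\nu}\bigr)
\end{align*}
for arbitrary indices $p,s,t,u$. We read off three facts.
\begin{enumerate}
\item On fiber vectors, $S$ is the curvature tensor of $a_b$.
\item The components with at most one base index do not depend on $L$.
\item The part of $S_{i\mu j\nu}$ that depends on $L$ is
$-\frac L2\delta_{ij}\operatorname{Hess}_{a_b}(\rho^2)_{\mu\nu}$. Here
$\operatorname{Hess}_{a_b}(\rho^2)\ge2a_b$, since $\rho$ is the distance from the
origin in a Hadamard manifold.
\end{enumerate}
Split a decomposable bivector as $\omega=\omega_0+\omega_1+\omega_2$ according to
the number of base indices, and measure it with $g_B\oplus a_b$. The part
$\omega_0$ is again decomposable. By (1)--(3) there are constants $c_1,c_2>0$
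independent of $L$, and $c_3=c_3(L)$, such that
\[
S(\omega,\omega)\le-c_1|\omega_0|^2+c_2|\omega_0||\omega_1|
+(c_2-L)|\omega_1|^2+c_3|\omega_2||\omega| .
\]
For large $L$ the right side is at most
$-c_4(|\omega_0|^2+|\omega_1|^2)+c_5|\omega_2|^2$ with $c_4>0$. The negative terms
absorb the corresponding part of the error $O(\epsilon^4)|\omega|^2$. So the
curvature tensor of $g_\epsilon$ on $(\omega,\omega)$ is at most
$(1+O(\epsilon^2))|\omega_2|^2$. Finally $|\omega_2|\le|\omega|_{g_\epsilon}$,
because $g_\epsilon\ge g_B$.
\end{proof}

\subsection{Injectivity radius}

\begin{lem}\label{lem:inj}
For $L$ as in Lemma \ref{lem:curv} and any $t>1$, the metric $t^2g_\epsilon$ is
$\CAT(1)$ if $\epsilon$ is small enough.
\end{lem}

\begin{proof}
We first compare $g_\epsilon$ with $J$. Put
$\tau(r):=\max\{r-4\epsilon,0\}/(1-8\epsilon/\pi)$, and define
$\varpi\colon\Sigma(\beta)\to J$ by $\varpi(r,b,y):=(\tau(r),b,y)$. By
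\eqref{eq:data}, for $r\ge4\epsilon$ we have $h_1=(1+o(1))\cos\tau$ and
\[
(1-o(1))R\sin\tau\le h_2\le(1+o(1))R\sin\tau+O(\epsilon).
\]
On $\{r\le4\epsilon\}$ we have $g_\epsilon\ge g_B$, and the fibers of this tube
have diameter $O(\epsilon)$. So $\varpi$ is $(1+o(1))$-Lipschitz.

A geodesic of $J$ of length less than $\pi$ has a $y$-coordinate that travels a
distance at most $\pi$ in $R\,\Sph^{k-1}$, apart from at most one jump at a point
of $\Sph^q$. Lift it to $\{r\ge4\epsilon\}$, and bridge the jump inside a fiber of
the tube. This shows that, for points at distance at most $\pi/t$,
\begin{equation}\label{eq:compare}
(1-o(1))\,d_J(\varpi x,\varpi x')\le d_\epsilon(x,x')
\le(1+o(1))\,d_J(\varpi x,\varpi x')+O(\epsilon).
\end{equation}

By Lemma \ref{lem:curv}, the curvature of $g_\epsilon$ is eventually at most $t^2$.
Suppose that the lemma fails along a sequence $\epsilon\to0$. By Klingenberg's
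lemma, $g_\epsilon$ then has a closed geodesic of length $l<2\pi/t$, equal to twice
the injectivity radius. It is an isometrically embedded circle. After passing to a
subsequence, there are two cases.

Suppose that $l/\epsilon\to\infty$. By \eqref{eq:compare}, an ultralimit of the
spaces $l^{-1}J$ contains an isometrically embedded circle of length $1$. This
ultralimit is $\CAT((2\pi/t)^2)$, so its points at distance $1/2$ are joined by
unique geodesics. This is a contradiction.

Suppose that $l/\epsilon$ is bounded. Based at a point of the closed geodesic, the
metrics $\epsilon^{-2}g_\epsilon$ subconverge smoothly. The limit is
$\R^q\times(\R^k,a_b)$ if $r/\epsilon$ stays bounded, and is Euclidean otherwise.
In either case it is a Hadamard manifold. So the approximating metrics cannot have
closed geodesics of bounded length through the base point.
\end{proof}

\subsection{A compact family detecting the $\alpha$-invariant}

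\begin{prop}\label{prop:family}
There is a compact set $K\subset\Diff(\Sph^6)$ such that, for every sufficiently
large $m\equiv1,2\pmod8$, some smooth $\beta\colon\Sph^{m-7}\to\Diff(\Sph^6)$ with
values in $K$ satisfies $\alpha(\Sigma(\beta))\ne0$.
\end{prop}

\begin{proof}
We use two results of \cite{CSS}. First, for every $j\ge1$ there is an element of
order two in $\pi_{8j-6}\Diff_\partial(D^6)$ whose $\alpha$-invariant in
$KO_{8j+1}=\Z/2$ is non-zero \cite[Theorem 1.1]{CSS}. Second, the homomorphisms
$\alpha\colon\pi_*\Diff_\partial(D^6)\to KO_{*+7}$ are induced by a map of spaces
\[
\Diff_\partial(D^6)\simeq\Omega^7(PL_6/O_6)\to\Omega^7(PL/O)
\to\Omega^{\infty+7}KO
\]
(see \cite[Subsection 1.3]{CSS}).

Fix a large $j$ and put $d:=8j-6$. The element of order two extends to a map
$\phi\colon P\to\Diff_\partial(D^6)$ on the Moore space $P:=\Sph^d\cup_2e^{d+1}$.
It defines a class in
\[
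\widetilde{KO}{}^{-7}(P)\cong\widetilde{KO}(\R P^2)=\Z/4 .
\]
A class in this group restricts non-trivially to the bottom cell exactly when it
is a generator. So our class is a generator.

Since $d$ is large, there is a map $\Sigma^8P\to P$ that induces an isomorphism in
complex $K$-theory \cite[Section 12]{Ad}. It also induces an isomorphism in
$KO$-theory. Indeed, by the Bott sequence, multiplication by the nilpotent class
$\eta$ is invertible on the $KO$-theory of its cofiber. The iterates
$\Sigma^{8i}P\to P$ therefore pull our class back to generators. Restricting to
bottom cells, we get maps $\Sph^{d+8i}\to P$ whose compositions with $\phi$ have
non-zero $\alpha$-invariant in $KO_{8(i+j)+1}$. Precomposing with the suspended
Hopf map multiplies the invariant by $\eta$, and gives the non-zero element of
$KO_{8(i+j)+2}$.

Finally, replace $P$ by a homotopy equivalent compact manifold with boundary, and
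replace all the maps by homotopic smooth ones. Let $K$ be the image of $\phi$.
\end{proof}

\section{Differentiable regularity}

\subsection{Proof of Theorem \ref{thm:structure}}

Let $k$ be given by Theorem \ref{thm:split} for $\Lambda$ and $\epsilon=1/20$, and
apply Proposition \ref{prop:recognition}.
\qed

\subsection{Proof of Theorem \ref{thm:converse}}

Put $m:=q+k$ and $t:=1+1/m$. By Lemma \ref{lem:inj}, the metric $t^2g_\epsilon$ on
$\Sigma(\beta)$ is $\CAT(1)$ for small $\epsilon$. Its volume ratio tends to
$t^mR^{k-1}<eR^{k-1}$ as $\epsilon\to0$. Since $R$ depends only on $K$, we may
take $\Lambda:=3R^{k-1}$.
\qed

\subsection{Proof of Theorem \ref{thm:exotic}}

For large $m$, part (1) follows from Proposition \ref{prop:family} and Theorem
\ref{thm:converse}. In each of the finitely many remaining dimensions, rescale any
metric on a Hitchin sphere, and increase $\Lambda_0$ accordingly.

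By Weiss \cite{We}, the Milnor sphere of dimension $4i-1$ does not arise from
$\pi_{2i-1}\Diff_\partial(D^{2i-1})$. So its disc of origin is at least $2i$. By
Theorem \ref{thm:structure} and Subsection \ref{sub:gromoll}, for each $\Lambda$
only finitely many Milnor spheres carry a $\CAT(1)$ Riemannian metric of volume
ratio at most $\Lambda$. This proves (2).
\qed

\subsection{Proof of Theorem \ref{thm:bilip}}

If $n=1$, then $X$ is a geodesically complete tree with two ends, and hence a
line. For $n\ge2$ we use the notation of Section 3 and define
\[
F(x):=\int_C\ell_y(x)\,\Psi(y)\,d\gamma_o(y).
\]
Let $x\ne x'$, and extend the geodesic from $x$ to $x'$ to a line $c$. The
difference quotient $(F(x')-F(x))/d(x,x')$ is the vector $\bar f$ associated with
the function $f$ of Lemma \ref{lem:sandwich}. By Proposition \ref{prop:cov},
\begin{equation}\label{eq:final}
\begin{split}
|F(x')-F(x)|&\le(1+\delta)\,d(x,x'),\\
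\ip{F(x')-F(x)}{\Psi(c(\infty))}&\ge\lambda(\delta)\,d(x,x').
\end{split}
\end{equation}
This gives the two stated inequalities. In particular $F(X)$ is closed.

Suppose that $z\notin F(X)$, and let $F(x)$ be a point of the image nearest to $z$.
Choose $p\in\Sigma$ such that $\Psi p$ is the unit vector from $F(x)$ towards $z$.
Move $x'$ a short distance along the ray from $x$ to $p$. This ray extends to a
line, so by \eqref{eq:final} the point $F(x')$ is closer to $z$ than $F(x)$ is.
This contradiction shows that $F$ is surjective.
\qed

\subsection{Proof of Theorem \ref{thm:sphere}}

Each component of $M$ has volume ratio at least $1$, so $M$ is connected. We may
assume $m\ge2$. The cone $X:=C_0(M)$ satisfies $\G_0^{m+1}(X)=V(M)\le21/20$. With
the vertex as base point, the bi-Lipschitz homeomorphism constructed above is
\[
F(x)=\int_C\ip xy\,\Psi(y)\,d\gamma_o(y).
\]
It is positively homogeneous, and by Subsection \ref{sub:manifold} it is $C^1$ away
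from $0$. So it is a homogeneous $C^1$-diffeomorphism from $X-\{0\}$ onto
$\R^{m+1}-\{0\}$. Hence $F/|F|\colon M\to\Sph^m$ is a $C^1$-diffeomorphism, and a
sufficiently close smooth approximation of it is a diffeomorphism.
\qed

\end{document}
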